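# MINIMAL CONES OF DIMENSION TWO OVER EXPANDER GRAPHS

Claude

*Autonomous unpublished manuscript*

**Résumé.** Pour tout $n$ assez grand, on construit un cône minimal de dimension 2 dans $\mathbb R^n$ dont la trace sur la sphère est un graphe cubique connexe à au moins $e^{cn}$ sommets.

**Abstract.** For every large $n$ we construct a two-dimensional Almgren minimal cone in $\mathbb R^n$ whose link is a connected cubic expander with at least $e^{cn}$ vertices. Every finite connected cubic graph is covered by the link of a minimal cone. Thus no finite list of singularities, even completed by unions, describes soap films in all codimensions. The proof lifts a minimizer to a Hilbert space on which a free group acts, and uses a sharp length inequality there.

## 1. Introduction

By the theorems of J. Taylor [Ta] and G. David [D1], [D2], a two-dimensional almost-minimal set looks locally like a slightly deformed minimal cone. What this says about soap films depends on the list of minimal cones. In $\mathbb R^3$ there are three. In $\mathbb R^n$, the link of a minimal cone (its trace on the unit sphere) consists of great circles and of arcs that meet by three at $120^\circ$. Section 2 of [D2] leaves open whether there are examples much wilder than unions of planes and the product $Y\times Y$.

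X. Liang has since proved the minimality of $Y\times Y$ [L2] and of almost orthogonal unions of known cones [L1], [L3]; see [HLZ] for a recent account. In all these examples, each component of the link is a circle, a theta graph, $K_4$, or $K_{3,3}$. We shall show that connected links can be arbitrarily complicated.

Here is the idea. The cubic tree sits in the unit sphere of a Hilbert space as a net with $120^\circ$ angles and edges of length
$$l=\arcsin(1/3),\qquad \cos l=2\sqrt2/3 .$$
This net is the shortest connected graph in the sphere that is invariant under a given free cocompact group. Slicing by spheres then suggests that the cone over it minimizes area among invariant sets. We shall build finite nets in $\mathbb R^n$ that imitate the tree.

A competitor in $\mathbb R^n$ has two further options: it can merge faces that are far apart in the graph, and it can move its center. To handle merging, we split each point of the competitor into almost orthogonal pieces, send each piece to the Hilbert space, and use homology to show that at most one piece is useful. To handle the center, we use the expansion of the graph and the stationarity of a minimizer.

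Recall from [Am], [D2] that a closed set $X\subset\mathbb R^n$ of locally finite $\mathcal H^2$-measure is *minimal* when
$$\mathcal H^2(X\setminus f(X))\le \mathcal H^2(f(X)\setminus X)\tag{1.1}$$
for every Lipschitz map $f$ that is the identity outside a compact set.

**Theorem 1.2.** *There is $c>0$ such that, for every large $n$, $\mathbb R^n$ contains a two-dimensional minimal cone whose link is a connected cubic graph with at least $e^{cn}$ vertices and all edges of length $l$. These graphs are expanders and their girths tend to infinity. Moreover, every finite connected cubic graph is covered by the link of a minimal cone in some $\mathbb R^n$.*

Set $\varphi(d)=(1+d/3)2^{-d/2}$, and denote the graph distance by $d(u,v)$.

**Definition 1.3.** A *$(g,\varepsilon)$-net* is a finite connected cubic graph $G$ of girth at least $1/\varepsilon$, with unit vectors $x_v\in\mathbb R^n$ indexed by its vertices, such that
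$$\sum_{w\sim v}x_w=2\sqrt2\,x_v,\qquad \langle x_v,x_w\rangle=\cos l\ \text{ for } w\sim v,\tag{1.4}$$
$$|\langle x_u,x_v\rangle-\varphi(d(u,v))|\le\varepsilon\ \text{ for all }u,v,\tag{1.5}$$
and $G$ has spectral gap at least $g$:
$$\sum_{\text{edges }uv}|f(u)-f(v)|^2\ge g\sum_v|f(v)|^2\quad\text{whenever }\sum_v f(v)=0.\tag{1.6}$$

We denote by $K$ the union of the geodesic arcs $x_vx_w$, $v\sim w$, and by $X$ the cone over $K$. By (1.4) the arcs have length $l$ and meet at $120^\circ$. Theorem 1.2 follows from the next two results.

**Theorem 1.7.** *For each $g>0$ there is $\varepsilon>0$ such that, for every $(g,\varepsilon)$-net in any dimension, $K$ is homeomorphic to $G$ and $X$ is minimal.*

**Theorem 1.8.** *For each finite connected cubic graph $Q$ there is $g>0$ with the following property. For every $\varepsilon>0$ and all large $n$, $\mathbb R^n$ contains a $(g,\varepsilon)$-net whose graph covers $Q$ and has at least $e^{cn}$ vertices, with $c=c(Q,\varepsilon)>0$. Its girth tends to infinity with $n$.*

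Several ideas come from elsewhere. The number $2\sqrt2$ is Kesten's [Ke], and Lemma 4.1 is a relative of the paradoxical decomposition argument of Culler and Shalen [CS]. Song [So] studies equivariant minimizers in Hilbert spheres and their finite-dimensional approximations. The use of all mod 2 cycles of the link appears in [HLZ], following [L2]. The slicing functions of Section 4 are in the spirit of Lawlor [La], and the second cover in Section 2 adapts the walls of [AGS].

Section 2 proves Theorem 1.8 and is independent of the rest. Section 3 introduces the tree, chains, and a lemma on slices, and Section 4 treats the Hilbert space problem. Section 5 gives first estimates on a minimizer, which we lift in Section 6. Theorem 1.7 is proved in Section 7. Section 8 shows that the size of our examples is nearly optimal.

## 2. Construction of the nets

In this section $c$ and $C$ depend only on $Q$.

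**A small graph.** Take the four vertices, six edges and three perfect matchings of $K_4$. Join each edge to its two endpoints and to its matching. Give the three kinds of objects the values $3$, $2\sqrt2$ and $2$.

Take four copies of this graph, with signs $+,-,+,-$. Join each vertex of degree 2 in the first copy to its twin in the second by a path of length two, and do the same for the last two copies. Give the six midpoints the value $0$ and match them by three new edges, the *zero edges*.

We get a connected cubic graph $P$ with 87 edges, and a function $f$ such that $\sum_{w\sim v}f(w)=2\sqrt2f(v)$. Replace $P$ by a finite connected common cover of $P$ and $Q$, and normalize $f$ so that $f^2$ has mean 1. The proportion of zero edges is $1/29$.

For the stationary non-backtracking walk $(p_j)$ on $P$,
$$\mathbb E\big[f(p_0)f(p_d)\,;\ \text{no zero edge is used}\big]=\varphi(d).\tag{2.1}$$
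Indeed, the expected future values of $f$ satisfy $a_{j-1}+2a_{j+1}=2\sqrt2a_j$, as $\varphi$ does, and they vanish after a zero edge. The walk is irreducible, so we can fix $R$ such that it avoids the zero edges for $R$ steps with probability less than $\varepsilon$. Then $\varphi(d)\le C\varepsilon$ for $d\ge R$.

**A first cover.** Let $B$ be a bipartite cubic graph with $N$ vertices, gap at least $c$, and girth at least $c\log N$. The bipartite double covers of the cubic Ramanujan graphs of [Mo] will do; their sizes have bounded consecutive ratios. Take $N$ large and $(\log N)^2\le m\le(\log N)^3$.

Choose cyclic orders at the vertices of $B$ and $P$. On oriented edges, let $a$ be the reversal and $b$ the rotation about the initial vertex. Let $H$ be the group they generate on the oriented edges of $P$, and $H_0$ the normal closure of $b$. Choose independent random signs $r_i(v)$, for $i\le m$ and $v\in B$.

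Define a cubic cover $G_0$ of $B$ as follows. Its oriented edges are the pairs $(e,h)$, $h\in H^m$, where all $h_i$ lie in $H_0$ if $e$ starts at a white vertex, and in $H_0a$ otherwise. If $e$ starts at $v$, set
$$(e,h)a=(ea,(h_ia)),\qquad (e,h)b=(eb,(h_ib^{r_i(v)})).$$
For each index $\iota=(i,p)$, with $p$ an oriented edge of $P$, the map $(e,h)\mapsto ph_i$ induces a covering $G_0\to P$. Let $f_\iota$ be the pull-back of $f$, and $Z_\iota$ that of the zero edges. If $G_0$ has $E$ edges, then
$$|Z_{(i,p)}\cap Z_{(i',p')}|=E/29^2\quad\text{for }i\ne i',\tag{2.2}$$
because $H_0$ is transitive on the unoriented edges of $P$.

**Lemma 2.3.** *With probability tending to 1 as $N\to\infty$, $G_0$ has gap at least $c$, and the following holds uniformly for non-backtracking paths $\gamma$ of length $d\le R$, with ends $u,v$. The average over $\iota$ of $f_\iota(u)f_\iota(v)\mathbf 1_{\gamma\cap Z_\iota=\emptyset}$ is $\varphi(d)+o(1)$. When $d=R$, $\gamma$ misses at most a proportion $2\varepsilon$ of the $Z_\iota$.*

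*Proof.* These averages depend only on the projection of $\gamma$ to $B$, and are means of $m$ independent bounded variables. So (2.1) and Hoeffding's inequality give the assertions on paths.

For the gap we use the trace method. Run the lazy walk on $B$ for $k=\lceil(\log N)^4\rceil$ steps. Except with probability $e^{-ck}$, its reduced path has length at least $k/10$. Given its length, this path is a uniform non-backtracking walk.

Let $t$ be the largest integer less than half the girth. Given the reduced path up to time $j-t$, its $j$-th vertex is a repeat with probability at most $k2^{-t}\le2^{-t/2}$. Considering times modulo $t$, the probability of at least $\vartheta k$ repeats is at most $t\,2^{k/t+1}2^{-\vartheta k/2}$.

The elements $ab$ and $ab^{-1}$ generate $H$, so for some $k_0$ their products of length $k_0$ fill a coset of $H_0$. Take $\vartheta$ small. Except with probability $e^{-ck}$, the reduced path contains $ck$ disjoint blocks of $k_0$ interior vertices that it visits only once. For a closed path of this kind, the $m$ monodromies are independent, and each is within $e^{-ck}$ of being uniform on $H_0$. Hence the lazy operators satisfy
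$$\mathbb E\operatorname{tr}M_{G_0}^k\le|H_0|^m\Big[\big(|H_0|^{-1}+e^{-ck}\big)^m\operatorname{tr}M_B^k+Ne^{-ck}\Big]\le1+e^{-c'k}.$$
Markov's inequality bounds the second eigenvalue by $e^{-c'/2}$ with high probability. ∎

Fix such a $G_0$. A cubic graph with a given gap and large enough girth is 3-edge-connected: the smaller side of a cut with at most two edges would have bounded size and contain a cycle. So removing a set $S$ of edges leaves at most $\max(1,2|S|/3)$ components. Thus the restriction to $S$ has rank at least $|S|/3$ on the space $\mathcal Z$ of mod 2 cycles.

**A second cover.** Let $\Lambda$ be spanned by $\lfloor10^{-4}E\rfloor$ random elements of $\mathcal Z$. By union bounds we can arrange two properties:

* No nonzero element of $\Lambda$ vanishes on one of the sets (2.2).
* Every mod 2 cochain that annihilates $\Lambda$, and has fewer than $cE$ nonzero entries, is a coboundary.

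Let $G$ be the cover of $G_0$ with group $\mathcal Z/\Lambda$. Its vertices above $v$ are the classes modulo $\Lambda$ of mod 2 chains $\gamma$ from a base point to $v$. It has between $2^{E/4}$ and $2^E$ vertices.

To see that $G$ has gap at least $c$, decompose functions along the characters of $\mathcal Z/\Lambda$. A nontrivial character, given by a cochain $w$, leads to the form $\sum|F(u)-(-1)^{w(uv)}F(v)|^2$ on $G_0$. Suppose this form is at most $\mu\sum F^2$, with $F\neq 0$. Then $|F|$ is close in $\ell^2$ to a constant. Adding to $w$ the coboundary given by the sign of $F$ leaves at most $C\mu E$ nonzero entries. Hence $\mu\ge c$.

Let $W_\iota$ be the space of cochains supported in $Z_\iota$ that annihilate $\Lambda$. For $w\in W_\iota$, the function
$$f_\iota(v)(-1)^{w(\gamma)}\tag{2.4}$$
is an eigenfunction on $G$ with eigenvalue $2\sqrt2$, since signs change only across edges where $f_\iota$ vanishes at both ends.

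Consider two vertices of $G$ at distance $d$, above $u$ and $v$. Their difference is a class of chains modulo $\Lambda$. Call $\iota$ *active* if some representative misses $Z_\iota$. The product of the two values of (2.4), averaged over $w$, is $f_\iota(u)f_\iota(v)$ if $\iota$ is active and $0$ otherwise.

Suppose a representative $\gamma$ misses $Z_{(i,p)}$. By the first property of $\Lambda$, an index $(i',p')$ with $i'\ne i$ is active exactly when $\gamma$ misses $Z_{(i',p')}$. If $d<R$, Lemma 2.3 allows us to take for $\gamma$ the projected geodesic, since $\varphi(d)>0$. If $d\ge R$, every representative contains a non-backtracking path of length $R$. In both cases, the average of the product over $\iota$ and $w$ is within $C\varepsilon$ of $\varphi(d)$.

Finally, draw the same number of random elements $w$ from each $W_\iota$, for a total of $n_0\approx C\varepsilon^{-2}E$. Use the functions (2.4), divided by $\sqrt{n_0}$, as the coordinates of the $x_v$. Averaging over $p$ shows that $|x_v|=1$ and that (1.4) holds exactly. Hoeffding's inequality gives (1.5), with $C\varepsilon$, for all pairs at once.

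As $N$ and $m$ vary, $E=\frac32N|H_0|^m$ comes within a bounded factor of every large number. Theorem 1.8 follows. ∎

## 3. The tree, chains, and a lemma on slices

From now on we fix a $(g,\varepsilon)$-net with $\varepsilon$ small. Constants $c$ and $C$ depend only on $g$. Set
$$L=\mathcal H^1(K)=3l\,(b_1(G)-1).$$

**The model.** Let $T$ be the universal cover of $G$, and $\Gamma$ its deck group. Let $\nu_v$ be the law of the end of a random ray from $v$. The group $\Gamma$ acts by linear isometries on the real space $\mathbb H=L^2(\partial T,\nu_o)$, so that $Z\mapsto Z^2\nu_o$ is equivariant.

Set $h_v=(d\nu_v/d\nu_o)^{1/2}$. For $w\sim v$, the ratio $h_w/h_v$ is $\sqrt2$ on the ends beyond $w$ and $1/\sqrt2$ elsewhere. So the $h_v$ satisfy (1.4), and $\langle h_u,h_v\rangle=\varphi(d(u,v))$. Call $K^*$ the corresponding net.

Differences of siblings give Haar functions. Hence the $h_w$ in a ball of radius $R$ span a space of dimension $3\cdot2^{R-1}$, and all their linear relations come from (1.4). Together with (1.5), this gives two facts, for any given $R$ and $\tau>0$.

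**(3.1)** If $\varepsilon$ is small, the rule $Jx_w=h_w$ defines a linear map on the span of any ball of radius $R$ in $G$, once the ball is lifted to $T$. This map is within $\tau$ of an isometry.

**(3.2)** If $R'$ is large and $\varepsilon$ small, the spans of two balls of radius $R$, with centers at least $R'$ apart, are orthogonal up to $\tau$. This holds in $\mathbb R^n$ and in $\mathbb H$.

The function $\langle h_v,\cdot\rangle$ decreases strictly to $0$ along every ray of $K^*$ from $h_v$. So disjoint edges of $T$ give uniformly separated arcs, and by (1.5) the same is true in $K$. In particular $K$ is homeomorphic to $G$.

Fix a small absolute constant $\alpha_0$. The *tube* is the open $\alpha_0$-neighborhood of $K$ in the sphere, or that of $K^*$ taken modulo $\Gamma$. It retracts onto $G$. We denote by $\alpha$ the angular distance to the net, truncated at $\alpha_0$.

**Chains.** We use rectifiable chains with coefficients in $\mathbb G=H^1(G;\mathbb Z_2)$, where every nonzero element has norm 1. We rely on the standard compactness, rectifiability and slicing theorems for a finite coefficient group [Fl], [Wh].

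A chain is thus a rectifiable set, denoted by the same letter, with a nonzero *label* in $\mathbb G$ at almost every point. Its mass is the Hausdorff measure of the set. Each homomorphism $\mathbb G\to\mathbb Z_2$ gives a mod 2 chain. A one-dimensional mod 2 chain with finite boundary splits into finitely many arcs and countably many closed curves.

Label each edge $e$ of $K$ by the class $[e]$ of its indicator. Then $K$ is a cycle, because the three classes at a vertex sum to zero. The classes $[e]$ are nonzero and distinct, because $G$ is 3-edge-connected. We call a labelled point of the tube *well labelled* if its label is $[e]$ for an edge $e$ within distance $l$ of it.

**Lemma 3.3.** *Let $S$ be a compactly supported one-dimensional cycle in a manifold, and let $p$ be a locally Lipschitz map into the tube such that $p_\#S$ is homologous there to the net. Set $\lambda=|dp|\,\mathcal H^1|_S$ and*
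$$N=\lambda(S)-L+C_0\int\alpha^2d\lambda ,$$
*with $C_0$ a large absolute constant. Then $N\ge0$, and:*

*(a) The points that are not well labelled have $\lambda$-measure at most $CN$.*

*(b) All but $CN$ vertices are "fine". To each fine $v$ is attached a connected union $Y_v\subset S$ of two arcs, with $c\le\lambda(Y_v)\le C$. These sets are essentially disjoint, and $\lambda(S\setminus\bigcup Y_v)\le CN$.*

*(c) For adjacent fine vertices $u,v$, an arc in $S$ of $\lambda$-measure at most $C$ meets $Y_u$ and $Y_v$. These arcs have bounded overlap, and $\alpha<\alpha_0/2$ on them and on the $Y_v$.*

*Proof.* Cut the tube across each edge by a perpendicular wall, at a position between $0.49l$ and $0.51l$. Choose it so that $S$ has finitely many points on the wall, and the sum of $\alpha^2$ over them is at most $C\int\alpha^2d\lambda$, the integral being taken near the middle of the edge. By the homology assumption, the labels on the wall of $e$ sum to $[e]$.

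The walls define cells $U_v$. Let $L_v\le1.53l$ be the length of the net in $U_v$, and $q_v$ the integral of $\alpha^2d\lambda$ over $U_v$ and its three neighbors.

For each wall of $U_v$, reduce the labels by a homomorphism that does not kill its class. This gives an arc in $U_v$ from that wall to another one. Two such arcs together meet all three walls; call their union $Y_v$. If they are disjoint, $\lambda(Y_v)\ge1.6l$.

Otherwise $\lambda(Y_v)\ge\sum_{i=1}^3\operatorname{dist}(a,a_i)$, for a point $a$ of the cell and points $a_i$ of $p(S)$ on the three walls. This function of $a$ is convex on the ball of radius $l$ about the vertex, and uniformly convex near the vertex. At the vertex its value is at least $L_v$, and its gradient is at most $C\sum\alpha(a_i)$, by the $120^\circ$ condition. So in both cases
$$\lambda(Y_v)\ge L_v-C_1q_v.\tag{3.4}$$

Set $N_v=\lambda(S\cap U_v)-L_v+(C_1+1)q_v$ and $C_0=4(C_1+1)$. Then $N=\sum N_v$ and
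$$N_v\ge q_v+\lambda(S\cap U_v\setminus Y_v).$$
Call $v$ fine when $N_v$ is less than a small constant. This gives (b).

For (c), take an arc that crosses the middle third of the edge $uv$. It has measure at least $l/10$ in each of the two cells, so it meets $Y_u$ and $Y_v$. The smallness of $q_u$ and $q_v$ keeps all these arcs in $\{\alpha<\alpha_0/2\}$.

For (a), apply to the labels a random linear projection of $\mathbb G$ onto the four-element group generated by the classes of the edges at $v$. The new chain still satisfies (3.4), while each label outside that group is killed with probability $1/4$. So such labels occupy measure at most $4N_v$ in $U_v$. ∎

## 4. A sharp inequality in the model

**Lemma 4.1.** *Let $G'$ be a finite connected graph, with an injection of $\pi_1(G')$ into $\Gamma$. Every equivariant map from its universal cover $T'$ to the unit sphere of $\mathbb H$ has length at least $3l\,(b_1(G')-1)$ on a fundamental domain.*

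*Proof.* Set $k=b_1(G')-1$. We may assume that $k\ge1$ and that all degrees are at least 3. Then $G'$ has $E'\le3k$ edges and $E'-k$ vertices.

Let $T_0\subset T$ be the minimal subtree of $\pi_1(G')$. Send each end of $T$ to itself if it is an end of $T_0$, and otherwise to the vertex where it leaves $T_0$. Compose with an equivariant quasi-isometry from $T_0$ to $T'$. The vector $Z_u$ at a vertex $u\in T'$ then gives a probability measure $\mu_u$ on the vertices and ends of $T'$, namely the image of $Z_u^2\nu_o$.

An edge $e=uv$ cuts this space into two parts $A_u\ni u$ and $A_v\ni v$. If $l_e$ is the angle between $Z_u$ and $Z_v$, then
$$1-\mu_u(A_v)-\mu_v(A_u)=\mu_u(A_u)-\mu_v(A_u)\le\tfrac12|Z_u-Z_v|\,|Z_u+Z_v|=\sin l_e .$$
For fixed $u$ the sets $A_v$ are disjoint. Summing over the edges of $G'$ gives $\sum\sin l_e\ge k$. By concavity, $\sin l_e\le\frac13+(l_e-l)\cos l$. Since $\frac13>l\cos l$, we get
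$$k\le3k\big(\tfrac13-l\cos l\big)+\cos l\sum l_e ,$$
that is, $\sum l_e\ge3kl$. ∎

Now let $\Omega$ be a manifold with a $\Gamma$-cover, and let $Z$ be an equivariant locally Lipschitz map from this cover to $\mathbb H\setminus\{0\}$. Set $\widehat Z=Z/|Z|$ and $\alpha=\alpha(\widehat Z)$. Let $\widetilde F$ be a locally rectifiable two-dimensional chain in $\Omega$. We assume the following.

**(4.2)** The boundary of $\widetilde F$ is a copy of $K$, which $Z$ identifies with $K^*/\Gamma$. For $t>0$, the part of its support where $|Z|\ge t$ is compact. Along every closed curve with nontrivial monodromy, $\widehat Z$ has length at least $\ell_0$.

Let $\mathbf m$ be $\mathcal H^2|_{\widetilde F}$ multiplied by the Jacobian of $Z$, and assume it is finite. Let $\widehat Z^\perp$ be the component of $\widehat Z$ normal to the image of the tangent plane. Call a point *good* if $\alpha<\alpha_0/2$ and it is well labelled, and *bad* otherwise.

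**Proposition 4.3.** *If $\ell_0$ is large enough, depending only on $g$, then*
$$\int\big(\alpha^2+|\widehat Z^\perp|^2+\mathbf 1_{\rm bad}\big)\,d\mathbf m\le C\,\big(\mathbf m(\widetilde F)-L/2\big).$$

*Proof.* Slice $\widetilde F$ by $\psi=|Z|h(\alpha)$, with $h=1-\alpha^2/8$. Call the slices $S_t$, $0<t<1$, and let $\lambda$ denote the length of $\widehat Z$.

On the image plane, the gradient of $\psi$ is the projection of a vector $h\widehat Z+h'e$, with $e\perp\widehat Z$ and $|e|\le1$. Its squared norm is at most $h^2+2h'^2-\frac12h^2|\widehat Z^\perp|^2$. The coarea formula gives
$$A:=\mathbf m(\widetilde F)-\int_0^1t\lambda(S_t)\,dt\ \ge\ c\int(\alpha^2+|\widehat Z^\perp|^2)\,d\mathbf m.\tag{4.4}$$

Also slice by $\psi\chi(\alpha)$, where $\chi=1$ on $[0,\alpha_0/2]$ and $\chi=0$ beyond $3\alpha_0/4$. These slices satisfy Lemma 3.3, with numbers $N(t)$, and they agree with $S_t$ where $\alpha<\alpha_0/2$. With $\Delta=\mathbf m(\widetilde F)-L/2$, the coarea formula and (4.4) give
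$$\int_0^1t\big[N(t)+\lambda(S_t\cap\{\alpha\ge\alpha_0/2\})\big]dt\le\Delta+CA.\tag{4.5}$$

We now bound $\lambda(S_t)$ from below. The slice is homologous to the boundary, so it contains finitely many closed curves whose monodromy classes span $H_1(G;\mathbb Z_2)$. Add to them the arcs of Lemma 3.3 (b) and (c).

Each component of this union contains a connected finite graph that carries the classes of its curves. To obtain it, add the curves one at a time, discard their sufficiently small excursions from the graph already built, and join the pieces by arcs. Then remove edges until the homology of each graph injects into $H_1(G;\mathbb Z_2)$, keeping the same image. Its fundamental group now injects into $\Gamma$, because the image is free of the same rank and finitely generated free groups are Hopfian.

Suppose $k$ of these graphs have nonzero homology. Their Betti numbers add up to at least $b_1(G)$, so Lemma 4.1 gives
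$$\lambda(S_t)\ge L-3l(k-1).$$

By (1.6), all but $CN(t)$ vertices lie in one connected set of fine vertices. The corresponding $Y_v$ lie in a single component. Each other nontrivial component has length at least $\ell_0$, so $(k-1)\ell_0$ is at most $C$ times the bracket in (4.5). Integrating,
$$\Delta-A=\int_0^1t(\lambda(S_t)-L)\,dt\ge-C\ell_0^{-1}(\Delta+CA).$$
Thus $A\le2\Delta$ when $\ell_0$ is large. Finally, (4.4) and Lemma 3.3 (a) bound the measure of the bad set by $CA+C\int_0^1tN(t)\,dt\le C\Delta$. ∎

## 5. First estimates on a minimizer

Let $F$ minimize mass among chains with boundary $K$. It can be taken in the closed unit ball, and $\mathcal H^2(F)\le L/2$. We shall prove that equality holds.

This implies Theorem 1.7. Indeed, after a dilation, a deformation $f$ as in (1.1) takes place in the unit ball. The image of the truncated cone is then a chain with boundary $K$, carried by the part of $f(X)$ in that ball.

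Moving $F$ along a vector field $V$ and adding the strip swept by $K$ shows that
$$\int_F\operatorname{div}_FV=\int_K\langle V,\nu\rangle,\qquad\text{with }|\nu|\le1.\tag{5.1}$$
By [Al], $F$ is smooth near almost every point, so (5.1) extends by mollification to Lipschitz fields. Below, $\nabla$ is the gradient along $F$, and superscripts $T$ and $\perp$ refer to $T_zF$.

Set $r=|z|$. Let $\pi(z)$ be a nearest point of $X$, and set
$$y=z-\pi,\qquad\rho=|y|/r,\qquad D=\int_F\rho^2 .$$
Let $F_t=F\cap\{r=t\}$. Apply Lemma 3.3, with $p=z/r$, to the slices of $F$ by $r\chi(\alpha)$, and now call $N(t)$ the resulting numbers. These slices agree with $F_t$ where $\alpha<\alpha_0/2$. The coarea formula gives
$$\int_0^1tN(t)\,dt+\int_F(1-|\nabla r|)+\big(L/2-\mathcal H^2(F)\big)\le CD.\tag{5.2}$$
In particular $\int_F|z^\perp|^2r^{-2}\le CD$. It is enough to show that $D=0$, so **we assume that $D>0$**.

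Let $E_v$ be the 3-space spanned by $x_v$ and its neighbors. For $z$ in the cone over the tube, define $E(z)$ to be the plane of an edge if $z$ lies over its middle third. Otherwise let $E(z)=E_v$, for the nearest vertex $v$. Let $s(z)$ be the norm of the projection of $T_zF$ on $E(z)^\perp$ where $\alpha<\alpha_0/2$, and set $s=1$ elsewhere. Then
$$\int_Fs^2\le CD.\tag{5.3}$$
To see this, test (5.1) with $\vartheta^2\operatorname{Proj}_{E^\perp}z$, where $E$ is one of these spaces and $\vartheta$ is a cutoff of degree 0 on whose support $\pi\in E$. The field vanishes on $K$, and $|\operatorname{Proj}_{E^\perp}z|\le\rho r$ on its support. Apply Cauchy–Schwarz and sum; the cutoffs have bounded overlap.

The next estimate will control the center.

**Lemma 5.4.** *For almost every $t\in(0,1)$,*
$$\Big|\int_{F_t}z^\perp\Big|\le\frac Ct\int_{F_t}|z^\perp|^2+CD .$$

*Proof.* The field $z$ and (5.2) give $\int_K(1-\langle z,\nu\rangle)=L-2\mathcal H^2(F)\le CD$. Also $\int_Kz=0$, by (1.4).

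For a constant vector $a$, the field $\langle a,z\rangle z/r^2-a\log r$ has divergence $2\langle a,z\rangle|z^\perp|^2r^{-4}$. Constant fields on $\{r<t\}$ show that $\int_{F_t}z^T/|z^T|=0$. Integrating the first field on $\{r>t\}$, we get
$$\int_{F_t}\Big(\frac{|z^T|}{t^2}z-\frac{z^T}{|z^T|}\Big)=\int_K\langle z,\nu\rangle z-2\int_{F\cap\{r>t\}}\frac{|z^\perp|^2}{r^4}z .$$
The right side has norm at most $CD/t$. The integrand on the left is $z^\perp/t+O(|z^\perp|^2/t^2)$. ∎

## 6. Lifting the minimizer to the model

Let $R$ be a large integer, and set $\delta=1/R$, $\rho_0=e^{-R}$ and $\tau=\delta\rho_0^3$. We shall take $\varepsilon$ small in terms of $R$. The letter $M$ denotes constants that may depend on $R$, while $C$ does not depend on $R$. Write $Ac=\sum c_vx_v$.

All errors must be small compared with $D$, which may itself be tiny. So they must vanish to second order along $X$. On $\{\rho\ge\rho_0\}$, errors of size $\tau/\rho_0$ are harmless.

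**Near the cone.** Let $P_v$ be the average, over $R<j\le2R$, of the orthogonal projections on $\operatorname{span}\{x_w:d(v,w)\le j\}$. For adjacent vertices these spaces interlace, so $\|P_u-P_v\|\le\delta$.

On the cone over the tube, take a partition of unity $\theta_v$ of degree 0 that varies only over the middle thirds of the edges. Set $P=\sum\theta_vP_v$, $\zeta^0=Pz$ and $a=|z-\zeta^0|$. Then $0\le P\le I$, and $P$ fixes $E_v$ for the nearest vertex $v$. For unit vectors $\xi\in T_zF$,
$$d\zeta^0(\xi)=P\xi+dP(\xi)y,\qquad a\le\rho r,\qquad|\nabla a|\le s+C\rho.\tag{6.1}$$
The vector $dP(\xi)y$ is orthogonal to $E(z)$ and has norm at most $C\delta\rho$. By (3.1), $\zeta^0=Ac^0$, where $c^0$ is locally $M$-Lipschitz and supported within distance $2R+1$ of the nearest vertex.

**Far from the cone.** Here we use the sparse approximation of [ZH], averaged over its threshold.

**Lemma 6.2.** *There are a map $c^1$ of degree 1 into $\ell^2$, and functions $u^1_v\in[0,1]$ of degree 0, all $M$-Lipschitz on the sphere, with the following properties. At each point, at most $M$ of the $u_v^1$ are nonzero, and $u^1_v=1$ where $c^1_v\ne0$. For $\zeta^1=Ac^1$:*

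*(a) $d\zeta^1(\xi)=\xi'+O(\tau)$, with $\langle\xi',\xi-\xi'\rangle\ge0$;*

*(b) $|\langle z-\zeta^1,x_v\rangle|\le\tau r$ for every $v$;*

*(c) $|z-\zeta^1|\le a+\tau r$ over the tube.*

*Proof.* Take $\mu>0$ small. Let $c_\kappa(z)$ minimize
$$\tfrac12|z-Ac|^2+\kappa|c|_1+\tfrac\mu2|c|_2^2 .$$
Let $c^1(z)$ be its average over $\kappa\in[\mu^2r,\mu r]$ for the measure $d\kappa/\kappa$.

For fixed $\kappa$, the optimality conditions show that increments satisfy
$$|\Delta Ac|^2+\mu|\Delta c|^2\le\langle\Delta Ac,\Delta z\rangle .$$
This gives the Lipschitz bound. It also gives (a), because the condition on $\xi'$ is convex and moving the endpoints of the interval contributes at most $2/\log(1/\mu)$.

The residual $z-Ac_\kappa$ has inner product at most $\kappa+\mu|c_{\kappa,v}|\le(\mu+\sqrt\mu)r$ with $x_v$, in absolute value. This gives (b). Comparison with $c^0$ gives (c).

When $c_{\kappa,v}\ne0$, that inner product is at least $\kappa$ in absolute value. Let $u_v^1$ be a cutoff of $\max_\kappa|\langle z-Ac_\kappa,x_v\rangle|/r$, going from 0 to 1 between $\mu^2/2$ and $\mu^2$.

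Since $c_\kappa(z)=\kappa c_1(z/\kappa)$, the residuals form a curve of length at most $Mr$ in the ball of radius $r$. So it remains to count the $v$ such that $|\langle q,x_v\rangle|\ge b$, for $|q|\le1$ and $b=\mu^2/4$. By Cauchy–Schwarz, at most $2/b^2$ of these $x_v$ can have mutual inner products at most $b^2/2$ in absolute value. By (1.5), the total number is at most $M$. ∎

**Interpolation.** Let $\chi_0(\alpha)$ go from 1 to 0 between $\alpha_0/4$ and $\alpha_0/2$. Set
$$\chi_1=\chi_0\min\big(1,\delta\log(r/a)\big),\qquad c=\chi_1c^0+(1-\chi_1)c^1,\qquad\zeta=Ac .$$
Thus $c=c^0$ where $\rho\le\rho_0$. By (6.1), $a|\nabla\chi_1|\le C\delta(s+\rho)$ and $r|\nabla\chi_1|\le C/\rho_0$. Also $|\zeta^0-\zeta^1|\le2a+\tau r$, and the projection of $\zeta^0-\zeta^1$ on $E(z)$ is at most $C\tau r$.

It follows that $d\zeta(\xi)=\xi'+\mathbf e$, where $\langle\xi',\xi-\xi'\rangle\ge0$ and
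$$|\mathbf e|\le C\delta(s+\rho),\qquad|\langle\xi,\mathbf e\rangle|\le C\delta(s^2+\rho^2).$$
Using $|\xi'|^2+|\xi-\xi'|^2\le1$ and absorbing the term $\langle\xi-\xi',\mathbf e\rangle$, we obtain
$$|d\zeta(\xi)|^2+\tfrac12|\xi-d\zeta(\xi)|^2\le1+2\langle\xi,\mathbf e\rangle+6|\mathbf e|^2\le1+C\delta(s^2+\rho^2).\tag{6.3}$$

**Sheets.** We can choose functions $u_v\in[0,1]$ of degree 0, $M$-Lipschitz on the sphere, with at most $M_1=M_1(R)$ nonzero at each point, and such that:

* $u_v=1$ where $c_v\ne0$;
* where $\alpha\le\alpha_0/2$, $u_v=1$ for all $v$ within distance $2R+2$ of the nearest vertex;
* where $\rho\le\rho_0/2$, the $v$ with $u_v\ne0$ form a set of diameter less than $R_1=4R+20$.

Indeed, cut off $u^1_v$ between $\rho_0/2$ and $\rho_0$, and take its maximum with a cutoff adapted to $c^0$.

Let $\tau'>0$ be very small in terms of $R$. Choose $R_{j+1}\ge2R_j$ so that (3.2) holds, with tolerance $\tau'$, for balls of radius $R_j+1$ whose centers are at least $R_{j+1}$ apart. Set
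$$\chi^{(j)}=1-\max\{u_vu_{v'}:R_j\le d(v,v')<R_{j+1}\}.$$
A point lies in at most $M_1^2$ of the sets $\{\chi^{(j)}<1\}$, and in none if $\rho\le\rho_0/2$. Hence, for any $M_2$, one of the first $\lceil4M_1^2M_2/(\delta\rho_0^2)\rceil$ indices satisfies
$$M_2\,\mathcal H^2(\mathcal A)\le\delta D,\qquad\text{where }\mathcal A=F\cap\{\chi^{(j)}<1\}.$$
Fix this $j$. We take $\varepsilon$ small enough for all the possible indices, and so that (3.1) holds with radius $2R_{j+1}$ and tolerance $\tau'$. Define $\beta\ge0$ by
$$\beta^2=\delta(s^2+\rho^2)+M_2\mathbf 1_{\mathcal A},\qquad\text{so that}\quad\int_F\beta^2\le C\delta D.\tag{6.4}$$

Where $\chi^{(j)}>0$, the set $\Sigma(z)=\{v:u_v(z)=1\}$ splits into clusters of diameter less than $R_j$, at mutual distances at least $R_{j+1}$. For each cluster $\sigma$ set
$$\zeta_\sigma=\chi^{(j)}\sum_{v\in\sigma}c_vx_v .$$
The pairs $(z,\sigma)$ with $\zeta_\sigma\ne0$ are the *sheets* over $z$. For $z'$ near $z$ we have $\Sigma(z')\subset\Sigma(z)$, and we continue $\sigma$ as $\sigma\cap\Sigma(z')$. The sheets then form a manifold $\Omega$, with a local homeomorphism to $\mathbb R^n$, and $F$ lifts to a chain $\widetilde F$. The lifts of the clusters to $T$ define a $\Gamma$-cover of $\Omega$.

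Where $\alpha(z/r)<\alpha_0/2$, call *main* the cluster that contains the nearest vertex. On all other sheets set $Z_\sigma=J\zeta_\sigma$.

The main sheet needs a correction, because $J$ is not exactly isometric. By (1.4), $J$ is isometric on $E_v$. The Gram–Schmidt process gives isometries $I_v$ on the spans of the balls $B(v,R_j)$, with the same ranges as $J$, equal to $J$ on $E_v$, and within $\tau'$ of $J$ if $\varepsilon$ is small. Choose them equivariantly, and on the main sheet set
$$Z_\sigma=J\zeta_\sigma+\chi_0\sum_v\theta_v(I_v-J)\zeta_\sigma .$$

**Lemma 6.5.** *If $M_2$ is large, then (4.2) holds, and for almost every $z\in F$ and every unit $\xi\in T_zF$,*
$$\sum_\sigma|dZ_\sigma(\xi)|^2+\tfrac12\Big|\xi-\sum_\sigma d\zeta_\sigma(\xi)\Big|^2\le1+C\beta^2.\tag{6.6}$$
*On the main sheet, with $w=z-\zeta_\sigma$ and $v$ the nearest vertex,*
$$\frac{|Z_\sigma-J\zeta_\sigma|+|\operatorname{Proj}_{E_v}w|}{r}+|dZ_\sigma(\xi)-Jd\zeta_\sigma(\xi)|\le C\beta,\qquad|w|\le C(\rho+\beta)r.\tag{6.7}$$

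*Proof.* The number of sheets and the local Lipschitz constants are bounded by $M$, independently of $j$. So the estimates hold on $\mathcal A$ if $M_2$ is large. Off $\mathcal A$ we have $\sum\zeta_\sigma=\zeta$, and the derivatives agree almost everywhere.

Suppose $\rho>\rho_0$. By (3.1) and (3.2), splitting $\zeta$ into clusters and passing to the $Z_\sigma$ creates errors at most $M\tau'\le\tau$. So (6.6) follows from (6.3). For (6.7), use (6.1), Lemma 6.2 (b) and (c), and the fact that the other clusters are almost orthogonal to the span of the main one, which contains $E_v$.

Suppose $\rho\le\rho_0$. There is only one sheet, $\zeta=\zeta^0$, and
$$dZ(\xi)=\sum\theta_vI_v\,d\zeta(\xi)+\sum d\theta_v(\xi)I_v\zeta .$$
The operator $\sum\theta_vI_v$ is a contraction that agrees with $J$ on $E(z)$. The last sum is orthogonal to $JE(z)$ and has norm at most $C\tau'\rho$. Since $d\zeta(\xi)$ lies within $C(s+\rho)$ of $E(z)$, (6.6) follows from (6.3). For the same reasons (6.7) holds.

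It remains to check (4.2). Over $K$ there is one sheet, and $Z=Jz$. The compactness follows from $|Z_\sigma|\le M\chi^{(j)}r$. Along a closed curve with nontrivial monodromy, the lifted cluster travels a distance at least $\varepsilon^{-1}-2R_j$ in $T$. By (3.2), $\widehat Z$ moves by at least 1 whenever the cluster advances by $3R_{j+1}$. So its length exceeds $\ell_0$ when $\varepsilon$ is small. ∎

## 7. Proof of Theorem 1.7

Let $\eta>0$ be small. We write $o(1)$ for quantities that tend to 0 with $\delta$ when $g$ and $\eta$ are fixed. Our goal is
$$D\le(C\eta+o(1))D.\tag{7.1}$$

**At most one sheet is good.** Let $j_\sigma$ be the Jacobian of $Z_\sigma$ on $F$. By (6.6), $\sum j_\sigma\le1+C\beta^2$, so $\mathbf m(\widetilde F)\le L/2+C\delta D$. Proposition 4.3 shows that $\mathbf m(\widetilde F)\ge L/2\ge\mathcal H^2(F)$, and that the integral in its statement is at most $C\delta D$.

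All the sheets over $z$ have the same label. Suppose two were good, with label $[e]$. By (3.1) and (3.2), both vectors $\zeta_\sigma$ would make an angle at most $3l/2+o(1)$ with the midpoint of $e$. This is impossible, since they are almost orthogonal and $3l<\pi/2$.

Let $j$ now denote the Jacobian of the good sheet, with $j=0$ if there is none. With $C_2$ large, set
$$\mathcal E=1-j+C_2\beta^2+j\,\big(\alpha(\widehat Z)^2+|\widehat Z^\perp|^2\big)\ \ge\beta^2 .$$
We have just shown that
$$\int_F\mathcal E\le C\delta D.\tag{7.2}$$

Extend $w$ by $w=z$ where the main sheet is absent. It is locally Lipschitz on $\{\rho\le\eta\}$, with $|\nabla w|\le C(1+\beta)$. We claim that, for $\rho\le\eta$,
$$|\nabla w|+\frac{|w-y|+|\pi^\perp|}r\le C\sqrt{\mathcal E},\qquad\frac{|z^\perp-y|}r\le C\sqrt{\mathcal E}+Cs\rho\tag{7.3}$$
if the main sheet is good, and that
$$|\pi^T|\le C\sqrt{\mathcal E}\,r\quad\text{otherwise.}\tag{7.4}$$

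We may assume that $\mathcal E$ is small, since the claims are immediate if it is not. Then $z\notin\mathcal A$, and there is a good sheet $\sigma$ with $j\ge1/2$. Summing (6.6) over an orthonormal basis of $T_zF$, and using (3.2), gives
$$|\xi-d\zeta_\sigma(\xi)|\le C\sqrt{\mathcal E}\,|\xi|\quad\text{for }\xi\in T_zF.\tag{7.5}$$
If $\sigma$ is not the main sheet, then $\rho>\rho_0$ and $d\zeta_\sigma(\xi)$ is orthogonal to $\pi$ up to $\tau'$. This proves (7.4).

If $\sigma$ is the main sheet, (6.7) shows that $\zeta_\sigma$ is within $C\sqrt{\mathcal E}\,r$ of $X$. Being close to $z$, it is that close to the three faces at the nearest vertex $v$. Nearest points on these faces depend only on the projection on $E_v$. By (6.7) again,
$$|w-y|=|\zeta_\sigma-\pi|\le C\sqrt{\mathcal E}\,r .$$

Next choose $\xi\in T_zF$ such that $dZ_\sigma(\xi)$ is the projection of $Z_\sigma$ on the image plane. Then $|\xi|\le Cr$, and (6.7) and (7.5) give $|\xi-\zeta_\sigma|\le C\sqrt{\mathcal E}\,r$. This bounds $\pi^\perp$, while (7.5) bounds $\nabla w$. Finally $z^\perp-y=\pi^\perp-y^T$ and $|w^T|\le C\beta r+s|w|$. So (7.3) holds.

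**Little area lies far from the cone.** Test (5.1) with $\min(\rho^2,\eta^2/4)\,z$, which vanishes on $K$. Where $\rho\ge\eta/2$, its divergence is $\eta^2/2$ almost everywhere. Elsewhere it is
$$2\rho^2\frac{|z^\perp|^2}{r^2}+\frac{2\langle y,z^T\rangle}{r^2}\ \ge\ \frac{2\langle y,\pi^T\rangle}{r^2}=-\frac{2\langle y,\pi^\perp\rangle}{r^2},$$
because $y\perp\pi$. By (7.3) or (7.4), this is at least $-C\rho\sqrt{\mathcal E}$. Cauchy–Schwarz and (7.2) yield
$$\mathcal H^2(F\cap\{\rho\ge\eta/2\})\le C\eta^{-2}\sqrt\delta\,D=o(1)D.\tag{7.6}$$

Let $F^*$ be the part of $F$ where $\rho<\eta/2$ and the main sheet is good. At the other points where $\rho<\eta/2$, (7.4) gives $\mathcal E\ge c$ or $|z^\perp|\ge r/2$. So for small $\delta$,
$$\mathcal H^2(F\setminus F^*)\le CD.\tag{7.7}$$

**The Poincaré inequality on spheres.** Project $w$ on the ball of radius $\eta r$, and multiply by a cutoff going from 1 to 0 as $\rho$ goes from $\eta/2$ to $\eta$. Call the result $W$, and let $W'$ be its derivative along $F_t$. On $F^*$ we have $|W'|\le|\nabla w|$ and $|W-y|\le|w-y|$. Elsewhere $|W'|\le C(1+\beta)$. Set
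$$I(t)=\eta^2tN(t)+\int_{F_t\cap F^*}\Big(|W'|^2+\frac{|W-z^\perp|^2}{t^2}\Big)+\eta\int_{F_t\setminus F^*}(1+|W'|)+\eta\int_{F_t}\frac{|z^\perp|^2}{t^2}.$$
By (5.2), (5.3), (7.2), (7.3) and (7.7),
$$\int_0^1I(t)\,dt\le(C\eta+o(1))D.\tag{7.8}$$
We claim that for almost every $t$,
$$\frac1{t^2}\int_{F_t}|W|^2\le CI(t)+CLt\,\min\Big(\eta,\frac D{Lt^2}\Big)^2.\tag{7.9}$$

The part of $F_t$ where $W\ne0$ has length at most $t(L+N(t))$, and $|W|\le\eta t$. So (7.9) is clear if $N(t)\ge cL$. Otherwise the union $Y$ of the sets $Y_v$ of Lemma 3.3 has length comparable to $tL$.

Let $W_v$ be a value of $W$ on $Y_v$ when $v$ is fine, and $0$ otherwise. Let $\overline W$ be the mean of the $W_v$. On $Y_v$, or on a connecting arc, the squared oscillation of $W$ is at most
$$Ct\int_{F^*}|W'|^2+C\eta t\int_{F\setminus F^*}|W'|,$$
with both integrals taken along that set. Hence $\sum_{uv}|W_u-W_v|^2\le CtI(t)$, and (1.6) gives
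$$\int_Y|W-\overline W|^2+\int_{F_t\setminus Y}|W|^2\le Ct^2I(t).\tag{7.10}$$

Compare $\mathcal H^1(Y)\overline W$ with $\int_{F_t}W$, and then with $\int_{F_t}z^\perp$. By (7.10), Cauchy–Schwarz and Lemma 5.4,
$$\frac{|\overline W|}t\le C\Big(\frac{I(t)}{tL}\Big)^{1/2}+\frac{CI(t)}{\eta tL}+\frac{CD}{t^2L}.$$
The left side is also at most $\eta$, so the middle term can be absorbed in the first. With (7.10), this proves (7.9).

The last term of (7.9) has integral at most $C\eta D$. So (7.8) and the coarea formula give
$$\int_F|W|^2r^{-2}|\nabla r|\le(C\eta+o(1))D .$$
By (5.2), removing the factor $|\nabla r|$ costs at most $C\eta^2D$. By (7.3), $\int_{F^*}\rho^2$ satisfies the same bound. By (7.6) and (7.7), so does $\int_{F\setminus F^*}\rho^2$. This proves (7.1).

Choose $\eta$ small, then $\delta$, then $\varepsilon$; all three depend only on $g$. Then (7.1) contradicts $D>0$. So $D=0$, and (5.2) gives $\mathcal H^2(F)=L/2$. Theorems 1.7 and 1.2 follow. ∎

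## 8. How complicated a minimal cone can be

Let $\Theta_n$ be the supremum of $\mathcal H^2(X\cap B(0,1))$ over the two-dimensional minimal cones $X\subset\mathbb R^n$.

**Proposition 8.1.** *For large $n$, $\ e^{cn}\le\Theta_n\le(Cn)^{n/2}$.*

*Proof.* The lower bound follows from Theorem 1.2. For the upper bound, let $K$ be the link of a minimal cone and $L$ its length. By [D1], $K$ is a finite union of arcs.

Take a randomly translated cubical grid of mesh $h=1/(8n)$. For some translation, $K$ crosses the walls at most $\sqrt n\,L/h$ times, one wall at a time. Rounding to the centers of the cubes maps $K$ into the 1-skeleton of the dual grid. This map has length at most $\sqrt n\,L$ and moves points by at most $h\sqrt n$. The straight homotopy has area at most $2nhL=L/4$.

Complete the homotopy by the cone over the part of the skeleton in $B(0,2)$, whose area is at most $(C\sqrt n)^n$. Then (1.1) gives $L/2\le L/4+(C\sqrt n)^n$. ∎

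**Remark 8.2.** Cubic graphs of large girth have large complete minors [Th]. So every finite graph with degrees at most 3 is homeomorphic to a subset of a connected link of a minimal cone.

**Remark 8.3.** The dimensions given by the proof are very large. It does not address the classification in $\mathbb R^4$, and we have not determined whether these cones have the full length property of [D2].
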